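\documentclass{amsart}
\usepackage{amssymb,amsmath,fullpage,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathrm M}
\newcommand{\Id}{\mathrm I_n}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\B}{\mathfrak B}
\newcommand{\V}{\mathcal V}
\newcommand{\HH}{\mathsf H}
\newcommand{\II}{\mathsf I}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sys}{sys}

\begin{document}

\title{Entropy rigidity along a unipotent direction and the dimension of Dirichlet improvable square matrices on curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

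\begin{abstract}
We prove a rigidity theorem for measures on $\SL(2n,\R)/\Gamma$ that are invariant under one block diagonal element and have positive entropy along one unipotent direction. When $\Gamma$ is $\SL(2n,\Z)$, or has algebraic entries and the support is compact, such a measure lies on an orbit of an algebraic subgroup, and within that orbit it has maximal entropy transversally to the given direction. We deduce that Marstrand's slicing bound, which holds for almost every line, holds for \emph{every} nondegenerate analytic curve of square matrices: for $\lambda$ close to $1$, the codimension of the $\lambda$-Dirichlet improvable points in the curve is at least the limit, as $\lambda'\downarrow\lambda$, of the codimension of the $\lambda'$-improvable matrices. We also obtain the sharp bound for the dimension of slices of limit sets of convex cocompact Kleinian groups with algebraic entries.
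\end{abstract}

\maketitle

\section{Introduction}

\subsection{Dirichlet's theorem on curves of square matrices}
Fix $n\ge2$ and write $\M=\M(n\times n,\R)$. For $\Phi\in\M$ consider the system
\[
\|\Phi\mathbf p-\mathbf q\|_\infty\le\lambda/N,\qquad 0<\|\mathbf p\|_\infty\le\lambda N,\qquad \mathbf p,\mathbf q\in\Z^n .
\]
Dirichlet's theorem gives a solution for all $N\ge1$ when $\lambda=1$. For $0<\lambda<1$, let $\mathrm{DI}_\lambda$ be the set of $\Phi$ for which there is a solution for all large $N$.

Davenport and Schmidt \cite{DS} showed that sets of this kind are null, and began the study of their intersections with curves. For vectors, Kleinbock and Weiss \cite{KW} treated nondegenerate curves and small $\lambda$, and Shah \cite{Shah} treated analytic curves and all $\lambda<1$. For square matrices, L.~Yang \cite{Yang} proved that $\varphi^{-1}(\mathrm{DI}_\lambda)$ is null whenever the analytic curve $\varphi:I\to\M$ satisfies:
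\begin{enumerate}[label=\textbf{A.\arabic*}]
\item\label{A1} $\det\varphi'$ does not vanish identically;
\item\label{A2} for some $s_0\in I$, the matrices $(\varphi(s)-\varphi(s_0))^{-1}$, where defined, affinely span $\M$.
\end{enumerate}
This was extended to rectangular matrices by Shah and L.~Yang \cite{SY} and by P.~Yang \cite{PY}, and strengthened to Birkhoff genericity by Solan and Wieser \cite{SW}.

These theorems say that a nondegenerate curve meets $\mathrm{DI}_\lambda$ as a random curve would, as far as measure can tell. Hausdorff dimension is a much finer test. The set $\mathrm{DI}_\lambda$ has positive codimension \cite{KM}, and by Marstrand's slicing theorem it has at least that codimension in \emph{almost every} line. Can a \emph{given} curve be exceptional? Put
\[
d(\lambda)=\lim_{\lambda'\downarrow\lambda}\dim \mathrm{DI}_{\lambda'} .
\]
By monotonicity, $d(\lambda)=\dim\mathrm{DI}_\lambda$ for all but countably many $\lambda$.

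\begin{theorem}\label{thm:DI}
There is $c_n>0$ such that for every analytic curve $\varphi:I\to\M$ satisfying \ref{A1} and \ref{A2}, and every $0<\lambda<1$,
\[
\dim\{s\in I:\varphi(s)\in\mathrm{DI}_\lambda\}\le\max\{\,d(\lambda)-(n^2-1),\ 1-c_n\}.
\]
\end{theorem}

\begin{remark}
1. Since $d(\lambda)<n^2$ by \cite{KM}, this contains the Diophantine theorem of \cite{Yang}.

2. Badly approximable matrices are Dirichlet improvable and have full dimension \cite{DS,Schmidt}. So $d(\lambda)\to n^2$ as $\lambda\to1$, and the first term is the maximum for all $\lambda\ge\lambda_0(n)$.

3. In that range, whenever $d(\lambda)=\dim\mathrm{DI}_\lambda$, no smaller bound holds for all curves. Indeed, the images of one curve under a positive measure set of similarities of $\M$ come within any given distance of the bound \cite[Ch.~13]{Mattila}.
\end{remark}

\subsection{Expanding curves and entropy rigidity}
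Let $G=\SL(2n,\R)$ and
\[
a(t)=\begin{bmatrix}e^t\Id&\\&e^{-t}\Id\end{bmatrix},\qquad
u(X)=\begin{bmatrix}\Id&X\\&\Id\end{bmatrix},\qquad
u^-(X)=\begin{bmatrix}\Id&\\X&\Id\end{bmatrix}.
\]
Put $U^+=u(\M)$, $U^-=u^-(\M)$ and $W=u(\R\Id)$. Let $S\cong\SL(2,\R)$ be generated by $W$ and $u^-(\R\Id)$. Set $a=a(\frac12\ln2)$, so that $au(X)a^{-1}=u(2X)$, and measure entropy in bits. The Haar measure then has entropy $n^2$.

For a closed set $K\subset G/\Gamma$, let $h(K)$ be the supremum of the entropies of $a$-invariant probability measures on $K_\infty=\bigcap_ta(t)K$, with $h(K)=0$ if there are none. By Dani's correspondence \cite{Dani}, Theorem \ref{thm:DI} is a consequence of the following.

\begin{theorem}\label{thm:curve}
Let $\Gamma=\SL(2n,\Z)$, let $x\in G/\Gamma$, and let $K\subset G/\Gamma$ be closed. If the analytic curve $\varphi$ satisfies \ref{A1} and \ref{A2}, then
\[
\dim\{s\in I:a(t)u(\varphi(s))x\in K\text{ for all large }t\}\le\max\{h(K)-(n^2-1),\ 1-c_n\}.
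\]
If $K$ is compact, $1-c_n$ can be replaced by $1/2$.
\end{theorem}

In \cite{Shah,Yang}, limits of the expanded Lebesgue measure on the curve are $W$-invariant, and Ratner's theorem \cite{Ratner} identifies them. If one expands a fractal measure on the curve, the invariance is lost. What survives is that the limit has positive dimension along $W$-orbits. Our main result is a substitute for Ratner's theorem under this hypothesis.

For an $a$-invariant ergodic probability measure $\mu$, let $\beta(\mu)\in[0,1]$ be the dimension of its leafwise measures along $W$ (see \S\ref{sec:leaf}).

\begin{theorem}\label{thm:rigid}
Let $\Gamma<G$ be a discrete subgroup whose elements have algebraic entries, and let $\mu$ be an $a$-invariant ergodic probability measure on $G/\Gamma$. Assume that $\mu$ has compact support or that $\Gamma\subset\SL(2n,\Z)$. If $\beta(\mu)>0$, then there are a real algebraic group $L$ with $S\subset L\subset G$ and a point $y\in G/\Gamma$ such that $\mu(Ly)=1$, the stabilizer of $y$ in $L$ is Zariski dense in $L$, and
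\[
h_\mu(a)\ \ge\ \dim(L\cap U^+)-1+\beta(\mu).
\]
\end{theorem}

Thus any positive entropy along $W$ forces all the other expanding directions of $L$ to contribute as much as they can. Only one diagonal element acts, so invariant measures are abundant, and without the hypothesis on $\beta$ their entropy can be arbitrarily small.

\begin{remark}
Several ideas in the proof come from earlier work. Extra invariance is produced by the divergence of nearby unipotent orbits, as in \cite{Ratner,Lin}; compare \cite{EK,BQ1}. Here the invariance holds only for blow-ups of $\mu$, in the spirit of \cite{Furst,Hochman}. It rests on the near independence of past and future, a weak form of the product structure in \cite{BPS}. Algebraic entries are used for a closing argument as in \cite{LM}. Solan \cite{Solan} has studied measures whose leafwise dimension is close to $1$. The height functions of Section \ref{sec:height} adapt those of \cite{EMM,BQ2}, and the contraction rate $1/2$ is that of Khalil \cite{Khalil}, who used it for divergent trajectories on curves.
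\end{remark}

\subsection{Slices of limit sets}
Furstenberg \cite{Furst} conjectured that Marstrand's bound holds for every non-principal slice of the product of a $\times2$-invariant set and a $\times3$-invariant set. Shmerkin \cite{Shmerkin} and Wu \cite{Wu} proved this, together with versions for self-similar sets. Since $\SL(2,\C)\subset\SL(4,\R)$, Theorem \ref{thm:rigid} gives a nonlinear counterpart.

\begin{theorem}\label{thm:klein}
Let $\Gamma<\SL(2,\C)$ be a convex cocompact group with algebraic entries and limit set $\Lambda$. Let $\delta_0\ge0$ be the supremum of the dimensions of the limit sets of those subgroups of $\Gamma$ which preserve a circle. Then every regular $C^1$ curve $\mathcal C\subset\C$ satisfies
\[
\dim(\Lambda\cap\mathcal C)\le\max\{\dim\Lambda-1,\ \delta_0\}.
\]
\end{theorem}

By Marstrand's theorem and the definition of $\delta_0$, the right side is exactly the supremum of the left side over all circles. If no circle has a non-elementary stabilizer, then $\delta_0=0$ and no slice is exceptionally large.

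We do not prove lower bounds on a given curve, we do not optimize $c_n$, and the argument does not apply to rectangular matrices.

The plan of the paper is the following.
\begin{enumerate}
\item Section \ref{sec:prelim} collects facts on leafwise measures and blow-ups.
\item Section \ref{sec:inv} proves translation invariance of blow-ups and deduces the entropy inequality.
\item Section \ref{sec:close} constructs $L$ and proves Theorem \ref{thm:rigid}.
\item Section \ref{sec:height} controls the visits of an expanding curve to the cusp and to orbits of proper subgroups.
\item Section \ref{sec:concl} proves Theorems \ref{thm:DI}, \ref{thm:curve} and \ref{thm:klein}.
\end{enumerate}

\begin{notation}
Logarithms are to base $2$ and $B(z,r)$ is an open ball. The groups of upper and lower block triangular matrices in $G$ are $P^+$ and $P^-$, and $g_{11},\dots,g_{22}$ are the blocks of $g$. The image of $X\in\M$ in $\overline\M=\M/\R\Id$ is $\bar X$. We write $\HH$ for Shannon entropy and $\II$ for mutual information. For a random vector $Z$, we write $Z_k$ for the dyadic cube of side $2^{-k}$ containing it.
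\end{notation}

\section{Preliminaries}\label{sec:prelim}

\subsection{Leafwise measures}\label{sec:leaf}
Let $\Gamma<G$ be discrete and let $\mu$ be a finite $a$-invariant measure on $G/\Gamma$. Let $V$ be one of $U^+,U^-,W$, identified with $\M$ or $\R$. The leafwise measures $\mu^V_x$ are Radon measures on $V$, defined up to scalars, with the following properties \cite[\S\S6--7]{EL}.
\begin{enumerate}[label=\textbf{L.\arabic*}]
\item\label{L1} If a bounded open set $\B\subset G$ injects into $G/\Gamma$, then the conditional measure of $\mu|_\B$ on the plaque $Vg\cap\B$ is the normalized restriction of $\mu^V_{g\Gamma}$ to $\{v:vg\in\B\}$.
\item\label{L2} On a conull set, $\mu^V_{vx}$ is proportional to the translate of $\mu_x^V$ by $-v$, and $\mu^V_{ax}$ is proportional to the image of $\mu^V_x$ under conjugation by $a$.
\item\label{L3} The limit $\lim_{r\to0}\log\mu^V_x(B(0,r))/\log r$ exists almost everywhere and equals the corresponding constant for the ergodic component of $x$. For $V=U^\pm$ this constant is the entropy of the component.
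\end{enumerate}
For $V=W$ we denote the limit by $\beta(x)$, or by $\beta(\mu)$ if $\mu$ is ergodic.

Until the end of Section \ref{sec:close}, $\mu$ is an ergodic probability measure, $h=h_\mu(a)$ and $\beta=\beta(\mu)>0$. We fix a small open neighborhood $\B$ of a point $g_*$ with $g_*\Gamma\in\operatorname{supp}\mu$. We let $\mu_\B$ be the normalized lift of $\mu$ to $\B$.

\begin{lemma}\label{lem:span}
There is a subspace $J\subset\M$ such that, for almost every $x$ and every $r>0$, the set $B(0,r)\cap\operatorname{supp}\mu_x^{U^-}$ spans $J$.
\end{lemma}
\begin{proof}
Call the span $J_r(x)$. By \ref{L2}, $J_r(a^{-1}x)=J_{r/2}(x)\subset J_r(x)$. The dimensions of the outer two spaces have the same distribution, so equality holds almost everywhere. Now use ergodicity.
\end{proof}

\begin{lemma}\label{lem:future}
The images of $\mu_\B$ in $P^-\backslash G$ and in $P^+\backslash G$ have upper local dimension at most $h$ almost everywhere.
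\end{lemma}
\begin{proof}
The first return of $g\in\B$ can be written $a^\tau g=g'\gamma$ with $g'\in\B$ and $\gamma\in\Gamma$. By discreteness there are $2^{O(\tau)}$ possibilities for $\gamma$ given $\tau$. As $\tau$ is integrable, the partition of $\B$ according to $(\tau,\gamma)$ has finite entropy.

Let $\tau_N$ be the time of the $N$th return. By the Shannon--McMillan--Breiman theorem and the formulas of Kac and Abramov, the cylinder of length $N$ containing a typical point has measure at least $2^{-(h+o(1))\tau_N}$. If $g_1,g_2$ lie in this cylinder, then $g_1g_2^{-1}\in a^{-\tau_N}\B\B^{-1}a^{\tau_N}$. Its upper right block is therefore $O(2^{-\tau_N})$, and so is the distance from $P^-g_1$ to $P^-g_2$. Since $\tau_{N+1}/\tau_N\to1$, the first assertion follows. For the second use $a^{-1}$.
\end{proof}

\subsection{Blow-ups}
On a Euclidean space fix a Lipschitz function $\chi$ with $1_{B(0,1)}\le\chi\le1_{B(0,2)}$. For a probability measure $m$ and $z\in\operatorname{supp}m$, define a Radon measure $m^{z,k}$ by
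\[
m^{z,k}(f)=\frac{\int f(2^k(y-z))\,dm(y)}{\int\chi(2^k(y-z))\,dm(y)} .
\]
For two sequences of random Radon measures, $\sigma\approx\sigma'$ means that $\sigma(f)-\sigma'(f)\to0$ in probability for every compactly supported Lipschitz $f$.

\begin{lemma}\label{lem:view}
Consider a sequence of random tuples $(k,m,m',z,z')$ in which $z$ has law $m$ given $(k,m,m')$. Then the laws of $m^{z,k}$ are tight for the vague topology. Suppose also that $2^k|z-z'|\to0$ in probability, and that there are couplings $\pi$ of $m$ and $m'$ with
\[
\EE\int\min(1,2^k|y-y'|)\,d\pi(y,y')\to0 .
\]
Then $m^{z,k}\approx m'^{\,z',k}$.
\end{lemma}
\begin{proof}
Covering $B(y,R2^{-k})$ by sets of diameter less than $2^{-k}$ shows that the integral of $1/m(B(z,2^{-k}))$ over that ball, with respect to $m$, is $O_R(1)$. By Fubini's theorem, every finite measure $\tau$ satisfies
\begin{equation}\label{eq:weak}
\int\frac{\tau(B(z,R2^{-k}))}{m(B(z,2^{-k}))}\,dm(z)=O_R(\|\tau\|).
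\end{equation}
Taking $\tau=m$ gives tightness.

Next let $\tau$ be the sum of the two marginals of $\min(1,2^k|y-y'|)\pi$, and let $f$ be supported in $B(0,R)$. Then $\int f(2^k(y-z))\,d(m-m')=O_f(\tau(B(z,R2^{-k})))$. Moving the center from $z$ to $z'$ changes the $m'$-integral by $o(1)\,m'(B(z,2R2^{-k}))$. By \eqref{eq:weak}, both errors divided by $m(B(z,2^{-k}))$ tend to $0$ in probability. Apply this to $f$ and to $\chi$.
\end{proof}

\section{Invariance of blow-ups and the entropy inequality}\label{sec:inv}

This section uses only that $\Gamma$ is discrete. Let $j$ be the dimension of the image of $J$ in $\overline\M$.

\begin{proposition}\label{prop:entropy}
We have $h\ge j+\beta$. Consequently $\Id\in J$ and $h\ge\dim J-1+\beta$.
\end{proposition}

The second sentence follows from the first, because $h\le\dim J$ by \ref{L3}.

\subsection{Coordinates}
Write $g\in\B$ as $g=u(X)pg_*$ with $p\in P^-$. For $p$ near $e$ and $X$ near $0$, define $\Psi_p$ by $P^-u(X)p=P^-u(\Psi_p(X))$. Explicitly,
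\begin{equation}\label{eq:psi}
\Psi_p(X)=(p_{11}+Xp_{21})^{-1}Xp_{22},\qquad \Psi_{\eps p}=\Psi_p\circ\Psi_\eps .
\end{equation}
The matrix $F=\Psi_p(X)$ is a coordinate for $P^-g$. In particular it is constant on $U^-$-plaques.

We regard $X,p,F$ as random variables on $(\B,\mu_\B)$, using a chart for $p$. By Fubini's theorem we can translate the dyadic grids so that all coordinates of $X,\bar X,p,F$ are almost surely normal in base $2$.

Lemma \ref{lem:future}, together with \ref{L1}, \ref{L3} and Fatou's lemma, gives
\begin{equation}\label{eq:ent}
\HH(F_k)\le hk+o(k),\qquad \HH(F_k\mid p)\ge hk-o(k),\qquad \HH(X_k\mid\bar X,p)\ge\beta k-o(k).
\end{equation}
Hence $\II(F_k;p)=o(k)$. By the chain rule, for all $l$ and $N$,
\begin{equation}\label{eq:indep}
\sum_{k\ge1}\II(F_{2N};p_{k+l}\mid p_k)\le l\,\II(F_{2N};p)=l\cdot o(N).
\end{equation}

Since $\beta>0$, the conditional measures on $W$-plaques have no atoms. On each plaque, add $1/2$ modulo $1$ to the distribution function. This defines a $\mu_\B$-preserving map
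\[
\Theta g=u(\rho(g)\Id)g,\qquad\rho(g)\ne0\text{ almost everywhere},
\]
which does not change $\bar X$ or $p$.

\subsection{Two descriptions of one blow-up}
Let $N\to\infty$. Choose $g$ with law $\mu_\B$, and independently choose $k$ uniformly in $\{1,\dots,N\}$. Let $l=l(N)$ tend to infinity slowly. Every requirement placed on $l$ below holds for each fixed $l$ as $N\to\infty$, and hence holds if the growth is slow enough.

For a random vector $Z$ and a discrete random variable $\xi$, put $[Z\mid\xi]=m^{Z,k}$, where $m$ is the conditional law of $Z$ given $k$ and $\xi$.

In each cube $p_k$ fix a point $p^*$ in the range of $p$. Put $\eps=p(p^*)^{-1}=e+O(2^{-k})$ and
\[
Z=\overline{\Psi_{p^*}^{-1}(F)}=\overline{\Psi_\eps(X)} .
\]
By \eqref{eq:psi},
\begin{equation}\label{eq:lin}
Z=\bar X+\overline{\xi_\eps(X)}+O(4^{-k}),\qquad
\xi_\eps(X)=X(\eps_{22}-\Id)-(\eps_{11}-\Id)X-X\eps_{21}X .
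\end{equation}
Define two random measures on $\overline\M$:
\[
\sigma(g)=[\bar X\mid p_{k+l}],\qquad \sigma^*(g)=[Z\mid p_k,F_l].
\]
Given $k$, the first depends only on $(\bar X,p)$, and the second depends only on $(F,p_k)$.

\begin{lemma}\label{lem:two}
$\sigma(g)\approx\sigma^*(g)$.
\end{lemma}
\begin{proof}
By martingale convergence there is $l'=l'(l)$ with
$\HH(F_l\mid\bar X_{l'},p_{l'})-\HH(F_l\mid\bar X,p)<1/l$. We claim that
\begin{align*}
[\bar X\mid p_{k+l}]&\approx[\bar X\mid p_{k+l},\bar X_{l'}]\approx[\bar X\mid p_{k+l},\bar X_{l'},F_l]\approx[\bar X\mid p_{k+l},F_l]\\
&\approx[Z\mid p_{k+l},F_l]\approx[Z\mid p_k,F_l].
\end{align*}
The first and third steps hold because $B(\bar X,l2^{-k})\subset\bar X_{l'}$ with probability tending to $1$.

For the second step, when $k\ge l'$ we have $\II(F_l;\bar X\mid p_{k+l},\bar X_{l'})<1/l$. By Pinsker's inequality, the expected total variation distance between the two conditional laws tends to $0$. So Lemma \ref{lem:view} applies.

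For the fourth step, $(p_{k+l},F_l)$ determines $\eps$ up to $O(2^{-k-l})$ and $X$ up to $O(2^{-l})$. By \eqref{eq:lin} it determines $Z-\bar X$ up to $O(2^{-k-l}+4^{-k})$. Apply Lemma \ref{lem:view} after a translation.

For the last step, $\II(F_{2N};p_{k+l}\mid p_k,F_l)\le\II(F_{2N};p_{k+l}\mid p_k)$, and the average of this over $k$ tends to $0$ by \eqref{eq:indep}. So the two conditional laws of $F_{2N}$ are close in total variation. Given $p_k$, the vector $Z$ is a uniformly Lipschitz function of $F$, and $2^{-2N}=o(2^{-k})$. Lemma \ref{lem:view} applies once more.
\end{proof}

\subsection{Shearing}
Given $g$ and $k$, choose points $g^{(i)}=u^-(Y_i)g$, $i\ge1$, independently from $\mu_\B$ conditioned on the $U^-$-plaque of $g$ and on $p_k$. Each pair $(g^{(i)},k)$ has the same law as $(g,k)$. Put
\[
v_i=2^k\bigl(Z(\Theta g^{(i)})-Z(\Theta g)\bigr).
\]

\begin{lemma}\label{lem:shear}
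The $v_i$ are uniformly bounded. In any limit in law as $N\to\infty$, they almost surely span a space of dimension at least $j$.
\end{lemma}
\begin{proof}
Matrix multiplication shows that the $p$-coordinate of $u^-(Y)g$ is $\eps'p$, where
\[
\eps'=\begin{bmatrix}\Id-XY+O(\|Y\|^2)&0\\Y&\Id+YX\end{bmatrix}.
\]
In particular $Y_i=O(2^{-k})$. Moreover
\[
\xi_{\eps'}(X')=XYX-(X'-X)Y(X'-X)+O(\|Y\|^2).
\]
By Lusin's theorem, $\rho(g^{(i)})-\rho(g)\to0$ in probability. By \eqref{eq:lin},
\[
Z(\Theta g)-Z(g)=\overline{\xi_\eps(X+\rho\Id)}-\overline{\xi_\eps(X)}+O(4^{-k}).
\]
Subtract this from the same identity for $g^{(i)}$, and use $Z(g^{(i)})=Z(g)$ and $\xi_{\eps'\eps}=\xi_{\eps'}+\xi_\eps+O(4^{-k})$. We find that $v_i$ is bounded and that
\[
v_i+\rho(g)^2\,2^k\bar Y_i\to0\quad\text{in probability}.
\]

Fix $\eta>0$. By normality, with probability $1-O(\eta)$ the point $p$ is at distance at least $\eta2^{-k}$ from the boundary of $p_k$, once $N$ is large. In that event the law of $2^kY_i$ is the normalized restriction of $\mu_y^{U^-}$, with $y=a^{-k}g\Gamma$, to a set between $B(0,c\eta)$ and $B(0,C)$. The law of $y$ is bounded by a fixed multiple of $\mu$.

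By Lemma \ref{lem:span} there are therefore $i_0$ and $c'>0$, independent of $N$, with the following property. With probability $1-O(\eta)$, some $j$ of the vectors $\rho(g)^22^k\bar Y_i$, $i\le i_0$, have exterior product of norm at least $c'$. This is a closed condition, so it passes to the limit.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:entropy}]
Lemma \ref{lem:two} applies to each of $g$, $\Theta g$, $g^{(i)}$ and $\Theta g^{(i)}$. Hence
\begin{equation}\label{eq:square}
\sigma^*(\Theta g)\approx\sigma(\Theta g)=\sigma(g)\approx\sigma^*(g)=\sigma^*(g^{(i)})\approx\sigma(g^{(i)})=\sigma(\Theta g^{(i)})\approx\sigma^*(\Theta g^{(i)}).
\end{equation}
The points $\Theta g$ and $\Theta g^{(i)}$ have the same $p_k$. Their distance tends to $0$ in probability, so with probability tending to $1$ they also have the same $F_l$. In that case the two ends of \eqref{eq:square} are blow-ups of the same measure, at points which differ by $2^{-k}v_i$.

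Pass to a subsequence along which $(\sigma(g),(v_i))$ converges in law, and denote the limit by $(\sigma,(v_i))$. Then $\sigma(\chi)=1$, and \eqref{eq:square} gives
\[
\sigma(f(\cdot-v_i))=\sigma(\chi(\cdot-v_i))\,\sigma(f)\qquad\text{for all }f\in C_c(\overline\M).
\]
So the group generated by the $v_i$ acts on $\sigma$ through a positive character. By Lemma \ref{lem:shear} it contains a discrete subgroup of rank $j$. For each $v$ in that subgroup, the character is at least $1$ at $v$ or at $-v$. Thus $\liminf_{R\to\infty}R^{-j}\sigma(B(0,R))>0$ almost surely. By Fatou's lemma,
\begin{equation}\label{eq:lower}
\liminf_{d\to\infty}\frac1d\,\EE\log\sigma(B(0,2^d))\ge j .
\end{equation}

We now bound the same quantity from above. Fix $d\ge1$ and put $e(k)=\HH(\bar X_k\mid p_{k+l})$. The entropy of a measure $m$ at scale $2^{-k}$ differs by $O(1)$ from $-\int\log m(B(z,2^{-k}))\,dm(z)$. Hence, given $k>d$,
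\[
\EE\log\sigma(g)(B(0,2^d))\le e(k)-\HH(\bar X_{k-d}\mid p_{k+l})+O(1).
\]
Since $F_{2N}$ and $p_{k-d+l}$ leave $O(1)$ choices for $\bar X_{k-d}$,
\[
\HH(\bar X_{k-d}\mid p_{k+l})\ge e(k-d)-\II(F_{2N};p_{k+l}\mid p_{k-d+l})-O(1).
\]
Finally,
\[
e(k)+\HH(X_k\mid\bar X,p)\le\HH(X_k\mid p_{k+l})+O(1)\le\HH(F_k)+O(1),
\]
so $e(k)\le(h-\beta)k+o(k)$ by \eqref{eq:ent}, uniformly in $l$.

Average over $k\le N$. The differences $e(k)-e(k-d)$ telescope, and the information terms contribute $o(1)$ by \eqref{eq:indep}. The mass of an open ball is lower semicontinuous and $\sigma(g)(B(0,2^d))\ge1$, so in the limit
\[
\EE\log\sigma(B(0,2^d))\le(h-\beta)d+O(1),
\]
with a constant independent of $d$. Comparison with \eqref{eq:lower} gives $j\le h-\beta$.
\end{proof}

\section{The closing argument}\label{sec:close}

We now assume the hypotheses of Theorem \ref{thm:rigid}. In $\bigwedge^n\R^{2n}$ put
\[
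e_+=e_1\wedge\dots\wedge e_n,\qquad \V=\operatorname{span}\{u^-(Y)e_+:Y\in J\},\qquad E(g)=g^{-1}e_+,\qquad\V(g)=g^{-1}\V .
\]
The space $\V$ is invariant under $a(t)$ and $u^-(J)$. Let $m=\dim\V$. The line $\R E(g)$ lies in $\V(g)$ and is a coordinate for $P^+g$.

\begin{proposition}\label{prop:alg}
For a set of $g\in\B$ of positive measure, $\V(g)$ is defined over $\overline{\mathbb Q}$.
\end{proposition}
\begin{proof}
By Egorov's theorem, choose $\Omega\subset\B$ of positive measure on which the bounds of Lemma \ref{lem:future} are uniform, as are the limits in \ref{L3} for the conditional measures on $U^-$-plaques and $W$-plaques. We may arrange that $\Omega$ has conditional measure at least $1/2$ in each $U^-$-plaque that it meets.

\smallskip\noindent\emph{Step 1: non-concentration.}
Let $Q$ be a polynomial on $J$ of degree at most $n$ and norm $1$. In a bounded region, the set $\{|Q|\le\delta\}$ has volume $O(\delta^{1/n})$ by Remez's inequality. The $r$-neighborhood of an algebraic hypersurface of bounded degree has volume $O(r)$ there \cite{Wongkew}. So this set is covered by $O(r^{1-\dim J})$ balls of radius $r=\delta^{1/n}$.

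Since $h>\dim J-1$, there is $c>0$ such that for $g\in\Omega$,
\begin{equation}\label{eq:nonconc}
\{u^-(Y)g\in\Omega:Y\in J,\ |Q(Y)|\le\delta\}\ \text{ has conditional measure }O(\delta^c).
\end{equation}
Since $\beta>0$, the same holds on $W$-plaques for polynomials in one variable.

If $\V'$ is any subspace of dimension less than $m$, some unit vector of $\V(g)$ is orthogonal to $\V'$. Its inner product with $E(u^-(Y)g)$ is a polynomial on $J$ whose norm is bounded below, by the definition of $\V$. Therefore, on each $U^-$-plaque,
\begin{equation}\label{eq:nonconc2}
\{g\in\Omega:\operatorname{dist}(E(g),\V')\le\delta\}\ \text{ has conditional measure }O(\delta^c).
\end{equation}

\smallskip\noindent\emph{Step 2: the set $\{\V(g):g\in\Omega\}$ is covered by $\delta^{-o(1)}$ balls of radius $\delta$.}
By Lemma \ref{lem:future}, the image of $\Omega$ in $P^+\backslash G$ meets at most $\delta^{-h-o(1)}$ cubes of a grid of side $\delta$.

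Let $g\in\Omega$. By \eqref{eq:nonconc2} there is $c_0>0$, independent of $g$, such that the $m$-tuples of points of $\Omega\cap u^-(J)g$ with $\|E(g_1)\wedge\dots\wedge E(g_m)\|\ge c_0$ have product conditional measure at least $4^{-m}$. The part of $\Omega$ lying over one cube has conditional measure at most $\delta^{h-o(1)}$. So these tuples meet at least $\delta^{-mh+o(1)}$ tuples of cubes, out of a total of at most $\delta^{-mh-o(1)}$.

If $g$ and $\tilde g$ share a tuple of cubes, then $\V(g)$ and $\V(\tilde g)$ are $O(\delta)$ apart. This proves the claim.

\smallskip\noindent\emph{Step 3: approximation by algebraic subspaces.}
Let $\Upsilon$ be a large constant; the constants in $O(T)$ below do not depend on it. For $T\ge1$ consider the $g\in\Omega$ such that
\[
a^{-T}g=g'\gamma,\qquad g'\in\Omega,\ \gamma\in\Gamma .
\]
Such a $\gamma$ has entries in a fixed number field and logarithmic height $O(T)$. This is clear if $\Gamma\subset\SL(2n,\Z)$. If $\mu$ has compact support, it holds because $\gamma$ is a product of $T$ elements of a fixed finite set.

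Sort these $g$ into classes according to the positions of $\V(g)$ and $\V(g')$ to within $2^{-\Upsilon T}$. By Step 2 there are $2^{o(T)}$ classes. By the Borel--Cantelli lemma, for almost every $g_0\in\Omega$ and all its large return times $T$, the class of $g_0$ has measure at least $2^{-cT/20}$. Fix such $g_0$ and $T$.

For $g$ in the class of $g_0$, put $\eta=\gamma^{-1}\gamma_0$, $b=g'g_0'^{-1}$ and $\tilde b=g_0g^{-1}$. We have $\eta\V(g_0)=\gamma^{-1}\V(g_0')$ and $\V(g)=\gamma^{-1}\V(g')$. Hence
\begin{equation}\label{eq:almost}
\operatorname{dist}(\eta\V(g_0),\V(g_0))\le2^{-\Upsilon T+O(T)} .
\end{equation}
Moreover
\[
2^{-T}g\eta g^{-1}=2^{-T}a^Tba^{-T}\tilde b=
\begin{bmatrix}b_{12}\tilde b_{21}&b_{12}\tilde b_{22}\\0&0\end{bmatrix}+O(2^{-T}).
\]

Call $g$ \emph{good} if $|\det b_{12}|$ and $|\det\tilde b_{21}|$ are at least $2^{-T/10}$. When $g'$ moves along a $W$-plaque, the first determinant is $\det(b_{12}+rb_{22})$, and $b_{22}$ is close to $\Id$. The second equals $\pm\det(gg_0^{-1})_{21}$. Along a $U^-$-plaque it is likewise a polynomial on $J$ of norm bounded below, because $\Id\in J$. The map $g\mapsto g'$ preserves measure. So by Step 1 the points which are not good have measure $O(2^{-cT/10})$.

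For good $g$, the operator $\bigwedge^n(2^{-T}g\eta g^{-1})$ is within $O(2^{-T})$ of a bounded operator with image $\R e_+$ and eigenvalue $\zeta=\det b_{12}\det\tilde b_{21}$, where $|\zeta|\ge2^{-T/5}$. The resolvent of this rank one operator is $O(|\zeta|^{-2})$ on the annulus $|\zeta|/4\le|z-\zeta|\le|\zeta|/2$. It follows that $\bigwedge^n\eta$ has a simple eigenvalue whose spectral projection $\Pi$ satisfies
\[
z(g):=\Pi E(g)=E(g)+O(2^{-2T/5}),
\]
and that $\Pi$ is a polynomial in $\bigwedge^n\eta$ of bounded degree with coefficients at most $2^{O(T)}$.

The eigenline $\R z(g)$ is algebraic, of bounded degree and logarithmic height $O(T)$. Since $E(g)\in\V(g)$, \eqref{eq:almost} shows that $z(g)$ is within $2^{-\Upsilon T+O(T)}$ of $\V(g_0)$.

By \eqref{eq:nonconc2} we can choose good points $g_1,\dots,g_m$ in the class, one after another, so that $E(g_i)$ is at distance at least $2^{-T/10}$ from the span of $z(g_1),\dots,z(g_{i-1})$. Let $\V_T$ be the span of all the $z(g_i)$. It has dimension $m$, it is algebraic of bounded degree and logarithmic height $O(T)$, and
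\[
\operatorname{dist}(\V_T,\V(g_0))\le2^{-\Upsilon T+O(T)} .
\]

\smallskip\noindent\emph{Step 4: stabilization.}
By the ergodic theorem, consecutive return times $T<T'$ of almost every $g_0$ eventually satisfy $T'\le2T$. If $\V_T\ne\V_{T'}$, Liouville's inequality shows that their distance is at least $2^{-O(T)}$. For large $\Upsilon$ this contradicts Step 3. So $\V_T$ is eventually constant, and equal to $\V(g_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $G_\V$ be the stabilizer of $\V$ in $G$. It contains $a(\R)$. There are countably many algebraic subspaces, so by Proposition \ref{prop:alg} and ergodicity $\mu$ is carried by a single orbit $G_\V y_0\cong G_\V/\Delta$.

Let $L_0$ be the Zariski closure of $\Delta$. By Chevalley's theorem $G_\V/L_0$ embeds equivariantly in a projective space, on which $a$ acts by a diagonalizable matrix with positive eigenvalues. Recurrent points there are fixed. So the image of $\mu$ in $G_\V/L_0$ is a point mass, say at $g_1L_0$. Put $L=g_1L_0g_1^{-1}$ and $y=g_1y_0$. Then $\mu(Ly)=1$, and the stabilizer of $y$ in $L$ is Zariski dense.

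For $V=W$ or $U^-$, almost every $\mu^V_x$ is now carried by countably many cosets of the linear subspace $L\cap V$. Since $\beta>0$ we get $W\subset L$. Since $h>\dim J-1$ we get $u^-(J)\subset L$. As $\Id\in J$, it follows that $S\subset L$.

Conversely, suppose $u^-(Y)\in L$. Then $u^-(Y)e_+\in\V$, and comparing the terms linear in $Y$ gives $Y\in J$. Conjugating by the Weyl element of $S$, we obtain $\dim(L\cap U^+)=\dim(L\cap U^-)=\dim J$. The inequality is now Proposition \ref{prop:entropy}.
\end{proof}

\section{Non-divergence and linearization}\label{sec:height}

In this section $\Gamma=\SL(2n,\Z)$, and $x$, $K$, $\varphi$ are as in Theorem \ref{thm:curve}.

\subsection{A frame along the curve}
Hausdorff dimension is countably stable and $\det\varphi'$ has isolated zeros. So we may restrict to a subinterval, rescaled to be $[0,1]$, on which $\varphi'$ is invertible. Conjugating everything by $\operatorname{diag}(-1,1,\dots,1)$ if necessary, we may assume $\det\varphi'>0$.

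Let $A(s)$ be an invertible solution of $2A'\varphi'+A\varphi''=0$, and put
\[
\psi=\begin{bmatrix}A&0\\A'&A\varphi'\end{bmatrix}u(\varphi),\qquad\text{so that}\qquad
\psi'=\begin{bmatrix}0&\Id\\A''A^{-1}&0\end{bmatrix}\psi .
\]
Then $\det\psi$ is a positive constant, and we scale $A$ to make it $1$. Conjugating the differential equation by $a^k$ gives
\begin{equation}\label{eq:frame}
a^k\psi(s+2^{-k}r)=(e+O(4^{-k}))\,u(r\Id)\,a^k\psi(s)\qquad(|r|\le1).
\end{equation}
We put $x_k(s)=a^k\psi(s)x$.

The next lemma is the only place where \ref{A2} is used; compare \cite[\S4]{Yang}.

\begin{lemma}\label{lem:nondeg}
Let $v$ be a vector in a finite-dimensional representation of $G$ which is not fixed by $G$. Then $\psi(s)v$ is fixed by $S$ for only finitely many $s\in[0,1]$.
\end{lemma}
\begin{proof}
Otherwise $\psi(s)v$ is $S$-fixed for all $s$, by analyticity. Its derivative is then $S$-fixed as well. By the differential equation the derivative is also contracted by $a$, so it vanishes. The stabilizer $L$ of the constant vector $\psi(s)v$ is thus a proper subgroup containing $S$ and all $\psi(s)\psi(s_0)^{-1}$.

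Write $L\cap U^+=u(J')$. Using the Weyl element of $S$, we get $L\cap U^-=u^-(J')$. Hence $J'\ne\M$. Taking double brackets shows that $XYX\in J'$ for $X,Y\in J'$. As $\Id\in J'$, the space $J'$ is closed under powers, and therefore under inverses.

Let $p=\psi(s_0)u(-\varphi(s_0))\in P^-$. For $s$ near $s_0$ we have $\psi(s)\psi(s_0)^{-1}\in P^-u(X)$ with $X\in J'$. Thus $\varphi(s)-\varphi(s_0)=\Psi_p(X)$, and by \eqref{eq:psi}
\[
(\varphi(s)-\varphi(s_0))^{-1}\in p_{22}^{-1}J'p_{11}+p_{22}^{-1}p_{21}.
\]
So any $n^2+1$ of these matrices are affinely dependent. After clearing denominators this is an analytic identity in $s_0$ and the other $n^2+1$ parameters. It therefore holds on all of $I$, contrary to \ref{A2}.
\end{proof}

\subsection{Height functions}
Consider the exterior powers of $\R^{2n}$ and of $\mathfrak g=\operatorname{Lie}(G)$. Write a vector as $v=\sum v_m$, where $v_m$ lies in the $S$-isotypic component of highest weight $m$. Put
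\[
|v|_R=\max_mR^m\|v_m\|,\qquad R_\theta(v)=\sup\{R>0:|v|_R\le\theta\},\qquad\sup\emptyset=0 .
\]
Thus $R_\theta(v)=\min_{m\ge1}(\theta/\|v_m\|)^{1/m}$ if $\|v_0\|\le\theta$, and $R_\theta(v)=0$ otherwise.

Fix $0<\alpha<1$ and $T\ge1$, and write $h_r=a^Tu(r\Id)$ for $|r|\le1$. From now on $C$ denotes constants depending only on $n$ and $\alpha$. We have
\begin{equation}\label{eq:vector}
R_\theta(h_rv)\le C2^{T/2}R_\theta(v),\qquad
\int_{-1}^1R_\theta(h_rv)^\alpha\,dr\le C2^{-\alpha T/2}R_\theta(v)^\alpha .
\end{equation}
The first bound is immediate. For the second, the top weight component of $u(r\Id)v_m$ is a polynomial $Q(r)$ of degree at most $m$ and norm comparable to $\|v_m\|$. It is expanded by $2^{mT/2}$ under $a^T$, and $\int_{-1}^1\|Q\|^{-\alpha/m}\le C\|v_m\|^{-\alpha/m}$.

Similarly, for $R\ge1$,
\[
\log|v|_R=\int_{\mathrm{SO}(2)}\log\|a(\ln R)\kappa v\|\,d\kappa+O(1),
\]
where $\mathrm{SO}(2)\subset S$. Identify a subgroup of a lattice with the exterior product of a basis. Averaging the usual inequality for covolumes gives
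\begin{equation}\label{eq:submod}
|\Delta\cap\Delta'|_R\,|\Delta+\Delta'|_R\le C|\Delta|_R|\Delta'|_R\qquad(R\ge1).
\end{equation}

Let $\mathcal W$ be a finite set of nonzero decomposable integer vectors in the spaces $\bigwedge^i\mathfrak g$, $0<i<\dim G$. None of them is fixed by $G$, since $\mathfrak g$ is simple. Let $\theta,\eps>0$ and $\theta_i=\eps^{i(2n-i)}$. For $1\le\omega\le2$ and $y=g\Gamma$ define
\[
f^{\rm cusp}_\omega(y)=\sup_\Delta R_{\omega\theta_{\operatorname{rk}\Delta}}(\Delta)^\alpha,\qquad
f^{\rm sing}_\omega(y)=\sum_{w\in\Gamma\mathcal W,\ R_{\omega\theta}(gw)\ge1}R_{\omega\theta}(gw)^\alpha .
\]
Here $\Delta$ runs over the nonzero proper primitive subgroups of $g\Z^{2n}$. Let $\sys(y)$ be the least sup norm of a nonzero vector of that lattice.

\begin{lemma}\label{lem:contract}
There is $D=D(n)\ge1$ with the following property. If $\eps$ is small enough in terms of $T$, then for some $B$ independent of $y$ and $\omega$,
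\begin{align*}
\int_{-1}^1f^{\rm cusp}_\omega(h_ry)\,dr&\le C2^{-\alpha T/2}f^{\rm cusp}_\omega(y)+B,\\
\int_{-1}^1f^{\rm sing}_\omega(h_ry)\,dr&\le C2^{-\alpha T/2}f^{\rm sing}_\omega(y)+B\sys(y)^{-D}.
\end{align*}
\end{lemma}
\begin{proof}
Write $f^{\rm cusp}_\omega(y)=R^\alpha$. By \eqref{eq:vector} we may assume $2^T\le R<\infty$. Put $R'=2^{-T}R$.

We claim that in each rank $i$ at most one $\Delta$ satisfies $|\Delta|_{R'}\le\omega\theta_i$. Suppose there were two. Since $\theta_i^2=\eps^{2q^2}\theta_{i-q}\theta_{i+q}$, \eqref{eq:submod} shows that their intersection or the saturation of their sum, call it $\Delta''$, satisfies $|\Delta''|_{R'}\le C\eps\,\theta_{\operatorname{rk}\Delta''}$. For small $\eps$ this excludes the ranks $0$ and $2n$, and gives $|\Delta''|_{2R}\le\theta_{\operatorname{rk}\Delta''}$. This contradicts the definition of $R$.

Apply the second bound of \eqref{eq:vector} to these at most $2n$ subgroups, and the first bound to all the others. This proves the first inequality.

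For the second, apply \eqref{eq:vector} to each term of $f^{\rm sing}_\omega(y)$. Any further term of $f^{\rm sing}_\omega(h_ry)$ is $O_T(1)$ and comes from an integer vector $w$ with $\|gw\|=O_{T,\theta}(1)$. By reduction theory $g$ can be chosen with $\|g^{\pm1}\|$ bounded by a constant times a fixed power of $1/\sys(y)$. So there are $O_{T,\theta}(\sys(y)^{-D})$ such $w$.
\end{proof}

We combine the two functions as follows.
\begin{itemize}
\item \emph{General case.} Take $\alpha=1/2$, $c=c_n=1/(8D)$, and $f_\omega=f^{\rm cusp}_\omega+(\kappa f^{\rm sing}_\omega)^{1/(2D)}$ with $\kappa>0$ small.
\item \emph{Compact case.} Take any $\alpha<1$, $c=\alpha/2$, and $f_\omega=f^{\rm sing}_\omega$.
\end{itemize}
Subgroups of rank one show that $\sys^{-\alpha}=O_\eps(f^{\rm cusp}_\omega)$. So Lemma \ref{lem:contract} and Jensen's inequality give, for $\kappa$ small enough and a new $B$,
\begin{equation}\label{eq:margulis}
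\int_{-1}^1f_\omega(h_ry)\,dr\le C2^{-cT}f_\omega(y)+B .
\end{equation}
In the compact case this is asserted for $y$ in a fixed compact set.

We now pass from $W$-orbits to the curve. Among the vectors which enter the definition of $f_2(\psi(s)x)$, only finitely many have radius $R$ at least $1$ for some $s\in[0,1]$. By Lemma \ref{lem:nondeg}, the set $\Sigma$ of parameters at which one of them is $S$-fixed is finite.

\begin{proposition}\label{prop:curveheight}
Let $I'\subset[0,1]\setminus\Sigma$ be closed, and put $\phi_k(s)=f_{1+1/k}(x_k(s))$ for $s\in I'$. Each $\phi_k$ is bounded. There is $B$ such that for all large $k$, every interval $Q\subset I'$ of length $2^{-k}$ and every $s\in Q$,
\[
\frac1{|Q|}\int_Q\phi_{k+T}\le C2^{-cT}\phi_k(s)+B .
\]
In the compact case we require $x_k(s)$ to lie in a fixed compact set.
\end{proposition}
\begin{proof}
At time $0$ all the radii are bounded uniformly on $I'$. So at time $k$ they are $O(2^{k/2})$, and $\phi_k$ is bounded.

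The $S$-module $\mathfrak g$ has highest weights $0$ and $2$ only. Hence $|\xi v|_R\le CR^2\|\xi\|\,|v|_R$ for $\xi\in\mathfrak g$ and $R\ge1$. By \eqref{eq:frame}, if $s'=s+2^{-k}r\in Q$, then $h_rx_k(s)=\exp(\xi)x_{k+T}(s')$ with $\|\xi\|=O_T(4^{-k})$. For $1\le R=O(2^{(k+T)/2})$, the element $\exp\xi$ therefore increases $|\cdot|_R$ by a factor at most
\[
1+O(2^{-k})\le\frac{1+1/k}{1+1/(k+T)},
\]
once $k$ is large. It follows that $\phi_{k+T}(s')\le f_{1+1/k}(h_rx_k(s))+1$. Now apply \eqref{eq:margulis}.
\end{proof}

\section{Conclusion}\label{sec:concl}

\subsection{Fractal measures on curves}
For the moment let $\Gamma<G$ be any discrete group. Let $x_k(s)=a^kx_0(s)$ be continuous curves on $[0,1]$ such that
\begin{equation}\label{eq:straight}
x_k(s+2^{-k}r)=(e+o(1))\,u(r\Id)\,x_k(s)\qquad\text{uniformly in $s$ and }|r|\le1 .
\end{equation}
Let $\nu$ be a probability measure on $[0,1]$ with $\nu(B(s,r))=O(r^\delta)$, where $\delta>0$. For $s$ with law $\nu$ and every $T$, telescoping gives
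\begin{equation}\label{eq:frost}
\liminf_{N\to\infty}\frac1N\sum_{k\le N}\HH(s_{k+T}\mid s_k)\ge\delta T .
\end{equation}
Fix a sequence of $N$ along which $\frac1N\sum_{k\le N}(x_k)_*\nu$ converges on $G/\Gamma\cup\{\infty\}$. Call the limit $\bar\mu$, and let $\mu$ be its restriction to $G/\Gamma$. The measure $\mu$ is $a$-invariant.

The \emph{children} of a dyadic interval of length $2^{-k}$ are its dyadic subintervals of length $2^{-k-T}$.

\begin{lemma}\label{lem:cover}
Let $b\ge0$ and $\eta>0$. For every large $T$ there is an open set $\mathcal N\subset G/\Gamma$ with $\mu(\{\beta\le b\}\setminus\mathcal N)<\eta$ and the following property. For large $k$, each dyadic interval of length $2^{-k}$ has at most $8\cdot2^{(b+\eta)T}$ children which meet $x_k^{-1}(\mathcal N)$.
\end{lemma}
\begin{proof}
By \ref{L3}, for large $T$ there is a compact set $\mathcal G$ with $\mu(\{\beta\le b\}\setminus\mathcal G)<\eta$, on which \ref{L2} holds and
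\[
\mu^W_y([-2^{-T},2^{-T}])\ge2^{-(b+\eta)T}\mu^W_y([-3,3])>0 .
\]
For any $y$, a $3\cdot2^{-T}$-separated subset of $\{r\in[-1,1]:u(r\Id)y\in\mathcal G\}$ has at most $2^{(b+\eta)T}$ elements. Indeed, the intervals of radius $2^{-T}$ about its points are disjoint, and each carries at least a fraction $2^{-(b+\eta)T}$ of the leafwise mass of $[-2,2]$.

Suppose the conclusion failed for arbitrarily small neighborhoods $\mathcal N$ of $\mathcal G$ and arbitrarily large $k$. Then compactness and \eqref{eq:straight} would produce a larger separated subset.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:curve}]
We use the notation of Section \ref{sec:height}. Suppose the set in question has dimension greater than $\delta>0$. By Frostman's lemma there are $t_0$ and a measure $\nu$ as above such that $a(t)u(\varphi(s))x\in K$ for all $t\ge t_0$ and $s\in\operatorname{supp}\nu$. Put $b=\max\{0,h(K)-n^2+1\}$. It suffices to show that $\delta\le\max\{b,1-c\}$, since in the compact case we may let $\alpha\to1$.

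\smallskip\noindent\emph{The limit measure.}
Let $z(s)=\operatorname{diag}(A(s),A(s)\varphi'(s))$. Then $\mu$ is supported on the closed set $\bigcup_sz(s)K_\infty$. Each $z(s)K_\infty$ is closed and $a$-invariant, so almost every ergodic component is supported on one of them. As $z(s)$ commutes with $a$, that component has entropy at most $h(K)$.

For a component with $\beta>b$, Theorem \ref{thm:rigid} therefore gives an orbit $Lg\Gamma$ with $S\subset L\ne G$. The intersection of $\Gamma$ with $g^{-1}Lg$ is Zariski dense in $g^{-1}Lg$. So the top exterior power of $\operatorname{Lie}(g^{-1}Lg)$ is spanned by an integer vector $w$, which that group preserves up to sign. Hence $lgw$ is $S$-fixed for every $l\in L$.

\smallskip\noindent\emph{Choice of parameters.}
Fix $\eta>0$. There are countably many $w$. So we can choose $\mathcal W$ and $\theta$ such that, outside a set of $\mu$-measure $\eta$, every point $g\Gamma$ with $\beta(g\Gamma)>b$ has an $S$-fixed vector of norm less than $\theta$ in $g\Gamma\mathcal W$. Choose $T$ large and $\mathcal N$ as in Lemma \ref{lem:cover}. Then choose $\eps$ and $\kappa$ as in Section \ref{sec:height}.

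Let $\mathcal Z=\{f_1=\infty\}$. This is the closed set where one of the vectors entering $f_1$ is $S$-fixed and has norm at most its threshold $\theta$ or $\theta_i$. Define $\mathcal Z^\circ$ in the same way with strict inequality. By avoiding countably many values of $\theta$ and $\eps$ we ensure that $\mu(\mathcal Z\setminus\mathcal Z^\circ)=0$.

Let $I'$ be a finite union of closed dyadic intervals, disjoint from $\Sigma$, with $\nu(I')>1-\eta$. Extend $\phi_k$ by zero outside $I'$. For a dyadic interval $Q$ of length $2^{-k}$ let $\phi(Q)$ be the mean of $\phi_k$ on $Q$. For large $k$, Proposition \ref{prop:curveheight} applies to every $Q$ with $\nu(Q)>0$. It shows that the mean of $\phi$ over the children of $Q$ is at most
\begin{equation}\label{eq:children}
C2^{-cT}\inf_Q\phi_k+B .
\end{equation}

Choose an open set $\mathcal O$ whose closure is compact and disjoint from $\mathcal Z$, and which contains all but $\eta$ of the mass of $\mu$ outside $\mathcal Z$. There is $M_0$ such that $f_{1+1/k}\le M_0$ on $\mathcal O$ for large $k$. Put $M=2^T(CM_0+B)$.

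As $y$ tends to a point of $\mathcal Z^\circ$, we have $f_1(y)\to\infty$. In the general case this also holds as $y\to\infty$, while in the compact case $\bar\mu(\{\infty\})=0$. The set $\mathcal Z^\circ\cup\{\infty\}$ is $W$-invariant. So by \eqref{eq:straight} there is an open set $\mathcal O'$, containing all but $\eta$ of its $\bar\mu$-mass, such that for large $k$
\[
s\in Q\subset I',\quad x_k(s)\in\mathcal O'\quad\Longrightarrow\quad\phi(Q)\ge2^T(M+B).
\]

\smallskip\noindent\emph{The entropy estimate.}
Define two probability vectors on the children $Q'$ of $Q$. The vector $\pi_1$ is proportional to $M+\phi(Q')$. The vector $\pi_2$ is uniform on the children meeting $x_k^{-1}(\mathcal N)$, and arbitrary if there are none. For $Q=s_k$ and $Q'=s_{k+T}$ put
\[
\ell_k(s)=-\log\max\{\pi_1(Q'),\pi_2(Q')\}+\log\frac{M+\phi(Q')}{M+\phi(Q)} .
\]
By Gibbs' inequality for $(\pi_1+\pi_2)/2$, the $\nu$-integral of the first term is at least $\HH(s_{k+T}\mid s_k)-1$. The second term telescopes in $k$, so its sums are bounded below. Hence \eqref{eq:frost} gives
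\[
\delta T-1\le\liminf_N\frac1N\sum_{k\le N}\int\ell_k\,d\nu .
\]

For large $k$ and $\nu$-almost every $s$, \eqref{eq:children} yields three bounds.
\begin{enumerate}[label=(\roman*)]
\item Always $\ell_k(s)\le T+C$, by using $\pi_1$.
\item If $s\in I'$ and $x_k(s)\in\mathcal O'$, then $\ell_k(s)\le(1-c)T+C$, again by using $\pi_1$.
\item If $x_k(s)\in\mathcal N\cap\mathcal O$, then $\phi(Q')\le M$, and using $\pi_2$ gives $\ell_k(s)\le(b+\eta)T+4$.
\end{enumerate}
By our choices, the open set $\mathcal O'\cup(\mathcal N\cap\mathcal O)$ has $\bar\mu$-measure at least $1-4\eta$. So along our sequence of $N$, the proportion of pairs $(s,k)$ covered by neither (ii) nor (iii) is at most $5\eta+o(1)$. We conclude that
\[
\delta T\le\max\{1-c,\ b+\eta\}\,T+5\eta T+C .
\]
Let $T\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:DI}]
Let $x=\Z^{2n}$ and $K^\lambda=\{\sys\le\lambda\}$. Taking $N=e^t$, we see that $\Phi\in\mathrm{DI}_\lambda$ exactly when $a(t)u(\Phi)x\in K^\lambda$ for all large $t$. By Theorem \ref{thm:curve} it remains to show that $h(K^\lambda)\le\dim\mathrm{DI}_{\lambda'}$ for $\lambda<\lambda'<1$.

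Let $\mu$ be an ergodic probability measure on $K^\lambda_\infty$ and let $y$ be a typical point. By \ref{L2} and \ref{L3}, the set $\mathcal E=\{X:u(X)y\in K^\lambda_\infty\}$ has dimension at least $h_\mu(a)$ in every neighborhood of $0$.

Expanding horospheres equidistribute, by mixing. So $a(t_1)u(\Phi_1)x=gy$ for some $t_1$ and $\Phi_1$, with $g$ as close to $e$ as we wish. There is a diffeomorphism $X\mapsto X'$ near $0$ such that $u(X')g=p(X)u(X)$, with $p(X)\in P^-$ close to $e$. The conjugates $a(t)p(X)a(-t)$ remain close to $e$ for $t\ge0$. Hence $\Phi_1+e^{-2t_1}X'\in\mathrm{DI}_{\lambda'}$ for all small $X\in\mathcal E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:klein}]
Identify $\C$ with a subalgebra of $\M(2\times2,\R)$ in the usual way. Then $\SL(2,\C)$ is a Zariski closed subgroup of $\SL(4,\R)$ containing $S$. The geodesic $a(t)g\Gamma$ has forward endpoint $g^{-1}\cdot0$.

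Parametrize an arc of $\mathcal C$ by $-\varphi(s)$, $s\in[0,1]$, and put
\[
x_0(s)=\operatorname{diag}\bigl(\varphi'(s)^{-1/2},\varphi'(s)^{1/2}\bigr)\,u(\varphi(s))\Gamma .
\]
The forward endpoint of $x_0(s)$ is $-\varphi(s)$, and \eqref{eq:straight} holds because $\varphi$ is $C^1$.

Let $\nu$ be a Frostman measure of exponent $\delta$ on $\{s:-\varphi(s)\in\Lambda\}$. By convex cocompactness, the limit $\mu$ is a probability measure on the compact set of frames with both endpoints in $\Lambda$. Its $U^+$-leafwise measures are carried by M\"obius images of $\Lambda$. So its ergodic components have entropy at most $\dim\Lambda$.

Apply Theorem \ref{thm:rigid} to a component with $\beta>0$. The group $L$ lies between $S$ and $\SL(2,\C)$. So either $L=\SL(2,\C)$, or $L$ has identity component $S$. In the first case $\beta\le\dim\Lambda-1$. In the second case the orbit is $Lg\Gamma$, where $\Delta=\Gamma\cap g^{-1}Lg$ preserves a circle. By Poincar\'e recurrence in $L/g\Delta g^{-1}$, almost every forward endpoint lies in a $\Gamma$-translate of the limit set of $\Delta$. Hence $\beta\le\delta_0$.

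Thus $\beta(y)\le b:=\max\{\dim\Lambda-1,\delta_0\}$ for $\mu$-almost every $y$. With $\mathcal N$ as in Lemma \ref{lem:cover} and $k$ large,
\[
\HH(s_{k+T}\mid s_k)\le4+(b+\eta)T+T\,\nu\{s:x_k(s)\notin\mathcal N\}.
\]
By \eqref{eq:frost}, $\delta\le b+2\eta+4/T$. Letting $T\to\infty$ and $\eta\to0$ gives $\delta\le b$.
\end{proof}

\end{document}
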